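\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\def\rH{{\mathrm H}}
\def\sH{{\mathsf H}}
\def\Eff{\overline{\mathrm{Eff}}}
\def\Pic{\mathrm{Pic}}
\def\Nef{\mathrm{Nef}}
\def\cF{\mathcal F}
\def\cO{\mathcal O}
\def\bP{\mathbb P}
\def\bQ{\mathbb Q}

\title[Failure of Manin's Conjecture]{Manin's Conjecture can fail without a geometric obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth rational varieties with big anticanonical divisor whose geometric exceptional set lies in a proper closed subset, but which violate the growth rate in Manin's Conjecture outside every thin set and over every number field. The failure persists after discarding all thin maps whose $a$ and $b$ invariants are at least those of the variety. It is caused by elliptic curves of large Mordell--Weil rank.
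\end{abstract}

\maketitle

\section{Introduction}

According to Manin's Conjecture (\cite{FMT89}, \cite{BM90}, \cite{Pey95}, \cite{Pey03}), the number of rational points of anticanonical height at most $B$ on a suitable variety $X$ has order $B(\log B)^{\rho(X)-1}$ once an exceptional set has been discarded. A guiding principle of the subject is that this set can be read off from geometry. Every thin map $Y\to X$ has invariants $(a,b)$ which predict $B^a(\log B)^{b-1}$ points on $Y$, and points should accumulate only when this prediction is at least as large as the one for $X$. The example of \cite{BT96} is of this kind. Lehmann, Sengupta, and Tanimoto \cite{LST22} used the principle to define the geometric exceptional set, and they proved that it is thin for big and nef polarizations. See \cite{Gao26} for the case of Fano threefolds.

We are interested in whether the principle is valid for the following class of varieties, which goes back to \cite{Pey03}.

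\begin{defi}
A smooth projective geometrically integral variety $X$ is called almost Fano if it has big anticanonical divisor, torsion-free geometric Picard group, and $\rH^i(X,\cO_X)=0$ for $i=1,2$.
\end{defi}

Following up on \cite[Section 5.1]{LST22}, Lehmann and Tanimoto \cite{LT26} recently disproved the thin set version of Manin's Conjecture for a rational almost Fano threefold. Their example obeys the principle: its excess points lie on surfaces with $a>1$, and what goes wrong is that the geometric exceptional set is not thin. This suggests two repairs. One could restrict the conjecture to varieties whose geometric exceptional set is thin, or one could discard the whole geometric exceptional set regardless of its size.

Our main theorem shows that neither repair works, so that the principle itself is false for rational almost Fano varieties. The invariants in the statement are recalled in Section \ref{sect:thin}. For the variety $X$ below they are $(a,b)=(1,3)$, and the predicted growth rate is $B(\log B)^2$.

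\begin{theo}\label{theo:main}
Let $5\le m\le 9$. There is a smooth projective rational variety $X$ over $\bQ$ of dimension $m+2$ and Picard rank $3$ with $-K_X$ big, and a divisor $V\subset X$, such that the following statements hold over every number field $k$.
\begin{enumerate}
\item The geometric exceptional set of $X_k$ is contained in $V(k)$.
\item Let $\mathcal E$ be the union of $V(k)$ and the sets $f(Y(k))$, where $f:Y\to X_k$ runs over all thin maps with $(a,b)\ge(1,3)$ in the lexicographic order. For every thin set $Z\subset X(k)$ there is a constant $\mathsf C>0$ such that
\[
\#\{\,x\in X(k)\setminus(\mathcal E\cup Z)\ |\ \sH_{-K_X}(x)\le B\,\}\ \ge\ \mathsf C\,B(\log B)^{m/2}
\]
for all sufficiently large $B$.
\end{enumerate}
\end{theo}

When $m=9$, even a bound by an unspecified power of $\log B$ would settle a well-known arithmetic question.

\begin{theo}\label{theo:ranks}
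Let $m=9$. If there is an elliptic curve of rank $r$ over $k$, then
\[
\#\{\,x\in (X\setminus V)(k)\ |\ \sH_{-K_X}(x)\le B\,\}\gg B(\log B)^{r/2}.
\]
In particular, if this counting function is $O(B(\log B)^{c})$ for some $c$, then the ranks of all elliptic curves over $k$ are at most $2c$.
\end{theo}

The divisor $-K_X$ is not nef. Thus our results do not decide Manin's Conjecture for smooth Fano varieties, and they do not contradict the conjectures of \cite{LST22}.

We start from the total space $U$ of an $m$-dimensional linear system of plane cubics. Borrowing a device from \cite{LT26}, we take $X$ to be a $\bP^1$-bundle over $U$ with big anticanonical divisor. The class $K_U$ is trivial on each cubic $C$, so every point of $C(k)$ of height at most $B^{1/2}$ contributes $\gg B$ points to $X$. If the Jacobian of $C$ has rank $r$, the total contribution is $\gg B(\log B)^{r/2}$, although the ruled surface over $C$ only has invariants $(1,2)$. N\'eron's method \cite{Ner52} of passing a cubic through $m$ rational points gives a non-thin set of fibers with $r\ge m$. (See \cite{LS22} for related results on non-thin sets of fibers of large rank.)

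The main work is to show that geometry does not detect this excess. We classify the thin maps with $(a,b)\ge(1,3)$ using the minimal model program, in the spirit of the adjunction theory of \cite{Fuj89}, \cite{Hor10}, and \cite{And13}. Away from $V$ they all come from multiplication maps on the cubics, and a sieve in the Mordell--Weil group avoids their images simultaneously.

\section{Preliminaries}

All fields have characteristic $0$ and varieties are integral. When no confusion can arise, a divisor and its pullbacks are denoted by the same letter.

\subsection{Curves and divisors}

Let $W$ be a normal $\bQ$-factorial projective variety. We write $\Eff^1(W)$ for its pseudo-effective cone and $\Nef_1(W)\subset N_1(W)$ for the dual cone. If $M$ is a Cartier divisor such that $K_W+M$ is pseudo-effective, we set
\[
\cF(W,M)=\{\,\alpha\in\Nef_1(W)\ |\ (K_W+M)\cdot\alpha=0\,\}.
\]
The dimension of a cone means the dimension of its span.

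\begin{lemm}\label{lemm:birational}
Suppose $W$ is $\bQ$-factorial and terminal and $\mu:W'\to W$ is a resolution. Then $K_{W'}+\mu^*M$ is pseudo-effective if and only if $K_W+M$ is. In this case $\mu_*$ identifies $\cF(W',\mu^*M)$ with $\cF(W,M)$.
\end{lemm}

\begin{proof}
We have $K_{W'}+\mu^*M=\mu^*(K_W+M)+E$, where $E$ is exceptional and has a positive coefficient along every exceptional divisor. This gives the first claim. It also shows that $\cF(W',\mu^*M)$ is orthogonal to all exceptional divisors. On the space of classes with this property $\mu_*$ is an isomorphism, with inverse dual to the pushforward of divisors. Both maps preserve nef curve classes.
\end{proof}

We will use two results over an algebraically closed field. The first is a special case of the existence of good minimal models over a base.

\begin{theo}[{\cite[Theorem 1.1]{HX13}}]\label{theo:hx}
Let $h:W\to P$ be a morphism of projective varieties with $W$ smooth. Suppose that the components of a general fiber of $W\to h(W)$ are points or curves of genus at least $1$. Then $W$ is birational over $P$ to a $\bQ$-factorial terminal projective variety whose canonical divisor is nef over $P$.
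\end{theo}

\begin{theo}[{\cite{BP08}, \cite[Section 4]{PT18}}]\label{theo:bp}
Let $Y\to W$ be a surjective morphism of smooth projective varieties with connected fibers. Let $\Theta$ be an effective $\bQ$-divisor such that $(Y,\Theta)$ is klt and $K_Y+\Theta$ has non-negative Iitaka dimension on a general fiber. Then $K_{Y/W}+\Theta$ is pseudo-effective.
\end{theo}

\subsection{Thin maps and the geometric exceptional set}\label{sect:thin}

Let $X$ be a smooth projective variety over a number field $k$. By a thin map we mean a morphism $f:Y\to X$ from a smooth projective variety which is generically finite onto its image and is not birational onto $X$. A subset of $X(k)$ is thin if it is covered by finitely many sets $f(Y(k))$ of this form. A set of points on an open subset of $X$ is called thin if it is thin in $X(k)$.

Suppose that $L=-K_X$ is big. If $f^*L$ is big, the invariants of $f$ are
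\[
a=\min\{\,t\in\mathbb R\ |\ K_Y+tf^*L\in\Eff^1(Y)\,\}
\]
and the dimension $b$ of the cone of classes in $\Nef_1(Y)$ orthogonal to $K_Y+af^*L$. Otherwise we put $a=b=\infty$. These numbers depend only on the birational class of $Y$ over $X$, by the proof of Lemma \ref{lemm:birational}. If $Y$ is geometrically integral, then passing to $\overline k$ preserves $a$ and does not decrease $b$. The identity map has invariants $(1,\rho(X))$.

A dominant map $f$ with $a=1$ is face contracting if $f_*$ is not injective on $\cF(Y,f^*L)$. The following definition is made in \cite[Section 5]{LST22} for big and nef divisors, and we use it without change for big divisors.

\begin{defi}
The geometric exceptional set of $X$ consists of the rational points of the augmented base locus $\mathbf B_+(L)$ and the sets $f(Y(k))$ for all thin maps $f$ such that either
\begin{enumerate}
\item $(a,b)>(1,\rho(X))$; or
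\item $(a,b)=(1,\rho(X))$, and $f$ is not dominant, or $\kappa(K_Y+f^*L)>0$, or $f$ is face contracting.
\end{enumerate}
\end{defi}

\subsection{Thin sets and specialization}

For a finite set $S$ of places of $k$ we write $k_S=\prod_{v\in S}k_v$.

\begin{theo}[{\cite[Theorem 3.5.3]{Ser08}}]\label{theo:serre}
Let $Y$ be a smooth geometrically integral variety over $k$ and let $Z\subset Y(k)$ be thin. Given a finite set of places $S_0$, there is a non-empty finite set $S$ of finite places, disjoint from $S_0$, and a non-empty open subset of $Y(k_S)$ which contains no point of $Z$.
\end{theo}

\begin{theo}[{\cite{Ner52}, \cite[Section 11.1]{Ser97}}]\label{theo:neron}
Let $\mathcal J$ be an abelian scheme over a smooth $k$-rational variety $Y$. Any $\mathbb Z$-linearly independent sections of $\mathcal J$ remain independent in $\mathcal J_y(k)$ for all $y\in Y(k)$ outside a thin set.
\end{theo}

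\section{Construction of the variety $U$}

\subsection{A family of plane cubics}

Fix $5\le m\le 9$ and a very ample linear system $P\cong\bP^m$ of plane cubics defined over $\bQ$. Such systems exist because a general projection of a smooth surface to $\bP^m$ is an embedding. We write $C_t$ for the cubic corresponding to $t\in P$, and $P^\circ\subset P$ for the open set of smooth cubics. Set
\[
U=\{\,(t,p)\in P\times\bP^2\ |\ p\in C_t\,\}.
\]
Let $\pi:U\to P$ be the projection and let $U^\circ=\pi^{-1}(P^\circ)$. Denote by $H$ and $\ell$ the hyperplane classes of $P$ and $\bP^2$. The other projection makes $U$ a $\bP^{m-1}$-bundle over $\bP^2$, whose fiber over $p$ is the hyperplane $P_p\subset P$ of cubics through $p$. Hence $U$ is smooth and rational of dimension $m+1$, and
\[
\Pic(U)=\mathbb ZH\oplus\mathbb Z\ell,\qquad -K_U=mH.
\]

For $t\in P^\circ$ let $J_t$ be the Jacobian of $C_t$. For $p\in C_t$ put $w(p)=[3p-\ell]\in J_t$. For each integer $n=3j+1$ we define a morphism over $P^\circ$ by
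\[
\varphi_n:U^\circ\to U^\circ,\qquad p\mapsto p+j\,w(p).
\]
Thus $\varphi_n(p)$ is the unique point linearly equivalent to $np-j\ell$. For $Q\in J_t$ we have
\begin{equation}\label{eq:phi}
\varphi_n(p+Q)=\varphi_n(p)+nQ,\qquad w(\varphi_n(p))=n\,w(p).
\end{equation}
In particular $\varphi_n$ is finite \'etale of degree $n^2$.

In the rest of this section the ground field is any algebraically closed field of characteristic $0$.

\begin{lemm}\label{lemm:sections}\leavevmode
\begin{enumerate}
\item Every closed point of the generic fiber of $\pi$ has degree divisible by $3$.
\item Suppose $\pi$ has a rational section over a hyperplane $P'\subset P$ that meets $P^\circ$. Then $P'=P_p$ for a unique $p$, and the section is $t\mapsto\varphi_n(t,p)$ for some $n$.
\item The only birational automorphism of $U$ over $P$ is the identity.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The Picard group of the generic fiber is a quotient of $\Pic(U)/\mathbb ZH$, so it is generated by $\ell$.

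(2) If $P'$ has no base point, then $\pi^{-1}(P')$ is a projective bundle over $\bP^2$, and the argument for (1) rules out a section. Otherwise, very ampleness shows that $P'=P_p$ and that its base scheme is the reduced point $p$. The system becomes free on the blow-up of $p$, and its total space is then a projective bundle over this blow-up. So the Picard group of the generic member of $P'$ is generated by $p$ and $\ell$. A class of degree one has the form $np-j\ell$ with $n=3j+1$.

(3) By (2), applied to the geometric generic fiber of $U\to\bP^2$, such a map is some $\varphi_n$. It has degree $n^2=1$ and $n\equiv1\pmod 3$, so $n=1$.
\end{proof}

\subsection{Adjoint divisors}

\begin{lemm}\label{lemm:rays}
Let $W_0$ be a $\bQ$-factorial terminal projective variety with a rational map $g:W_0\dashrightarrow U^\circ$ that is generically finite onto its image. Assume that $h=\pi\circ g$ extends to a morphism $W_0\to P$ and that $K_{W_0}$ is nef over $P$. Let $R$ be a $K_{W_0}$-negative extremal ray with $(K_{W_0}+mH)\cdot R\le0$, and let $\psi:W_0\to T$ be its contraction.

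Then $(K_{W_0}+mH)\cdot R=0$, and $h$ maps a general fiber of $\psi$ birationally onto a hyperplane of $P$.
\end{lemm}

\begin{proof}
Since $K_{W_0}$ is nef over $P$, we have $H\cdot R>0$. So $h$ is finite on the fibers of $\psi$, which therefore have dimension at most $m$. Define $\tau\ge m$ by $(K_{W_0}+\tau H)\cdot R=0$.

Suppose that $G$ is an $m$-dimensional subvariety of a fiber of $\psi$. Then $G$ dominates $P$. The generic fiber of $h$ is normal of dimension at most $1$, so $g$ is defined on all of it. It sends the generic point of $G$ to a closed point of the generic cubic. Lemma \ref{lemm:sections}(1) yields
\begin{equation}\label{eq:three}
H^m\cdot G\ge3.
\end{equation}

We first show that $\psi$ is not birational, using a vanishing argument as in \cite{Kaw91}. Suppose it is. The divisor $-mH-K_{W_0}$ is $\psi$-nef and $\psi$-big, so Kawamata--Viehweg vanishing gives $R^i\psi_*\cO(-mH)=0$ for $i>0$. Let $s\ge1$ be the largest dimension of a fiber, and let $G$ be an $s$-dimensional component of a fiber. The functor $R^s\psi_*$ is right exact, so $\rH^s(G,\cO_G(-mH))=0$. A general linear projection gives a finite map $G\to\bP^s$, and the trace splits $\cO_{\bP^s}$ off the direct image of $\cO_G$. Hence $\rH^s(\bP^s,\cO(-m))=0$. It follows that $s=m$ and $\dim W_0=m+1$.

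Let $\Gamma\subset W_0$ be the preimage of a general line of $P$. It is an irreducible terminal surface, hence smooth. By Bertini's theorem $C=G\cap\Gamma$ is an integral curve. It is contracted by the birational morphism $\psi|_\Gamma$, so $C^2<0$. On the other hand, \eqref{eq:three} gives
\[
K_\Gamma\cdot C=(m-1-\tau)\,H^m\cdot G\le-3.
\]
This contradicts the inequality $K_\Gamma\cdot C+C^2\ge-2$.

Thus a general fiber $G$ of $\psi$ has dimension $s$ with $1\le s\le m$. It is terminal and $K_G\equiv-\tau H$. Cutting it by $s-1$ general hyperplanes of $P$ gives a smooth connected curve whose canonical degree is $(s-1-\tau)\,H^s\cdot G<0$. Therefore
\[
(\tau+1-s)\,H^s\cdot G=2.
\]
The case $s=m$ is excluded by \eqref{eq:three}. The only remaining possibility is $s=m-1$, $\tau=m$, and $H^{s}\cdot G=1$.
\end{proof}

\begin{prop}\label{prop:U}
Let $W$ be a smooth projective variety and let $g:W\to U$ be generically finite onto its image. Assume that the image meets $U^\circ$. Then $K_W+mH$ is pseudo-effective. Furthermore, either $\dim\cF(W,mH)\le1$, or $g=\varphi_n\circ\mu$ for some $n$ and some birational map $\mu:W\dashrightarrow U$.
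\end{prop}

\begin{proof}
Put $h=\pi\circ g$. A component of a general fiber of $h$ is either a point or a curve dominating a smooth cubic. So Theorem \ref{theo:hx} provides a model $W_0$ to which Lemma \ref{lemm:rays} applies. That lemma and the cone theorem (\cite[Theorem 3.7]{KM98}) show that $K_{W_0}+mH$ is nef. By Lemma \ref{lemm:birational}, $K_W+mH$ is pseudo-effective and $\cF(W,mH)\cong\cF(W_0,mH)$. There are two cases.

\textbf{Case 1:} $K_{W_0}+mH$ is positive on every $K_{W_0}$-negative extremal ray.

By the cone theorem, every $\alpha\in\cF(W_0,mH)$ satisfies $K_{W_0}\cdot\alpha\ge0$, and hence $H\cdot\alpha=0$. If $h$ is generically finite onto its image, then $H$ is big and $\alpha=0$. Otherwise, let $c$ be the class of a component of a general fiber of $h$. Any divisor $N$ with $N\cdot c>0$ becomes big after adding a large multiple of $H$, so $N\cdot\alpha\ge0$. This forces $\alpha$ to be proportional to $c$. Thus $\dim\cF(W,mH)\le1$.

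\textbf{Case 2:} $K_{W_0}+mH$ vanishes on some $K_{W_0}$-negative extremal ray.

Let $\psi:W_0\to T$ be the contraction of this ray. Its geometric generic fiber is birational to a hyperplane of $P$, and $g$ defines a rational section of $\pi$ over this hyperplane. Apply Lemma \ref{lemm:sections}(2). The resulting base point is unique, so it is defined over the function field of $T$. After replacing $T$ by a smooth projective model, it gives a morphism $\beta:T\to\bP^2$. The map $(\psi,h)$ identifies $W$ birationally with the $\bP^{m-1}$-bundle
\[
W'=T\times_{\bP^2}U,
\]
and it identifies $g$ with the projection $W'\to U$ followed by some $\varphi_n$. In particular $\beta$ is generically finite onto its image. If $\beta$ is birational onto $\bP^2$, we obtain the second alternative. Assume that it is not.

Since $K_{U/\bP^2}=-mH+3\ell$, the divisor $K_{W'}+mH$ is the pullback of $K_T+3\ell$. We claim that $K_T+3\ell$ is big when $\dim T>0$. On a curve it has positive degree. If $T$ is a surface, then $\deg\beta\ge2$. The preimage $C$ of a general line is then a smooth connected curve with
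\[
h^0(C,K_C+\ell)=g(C)-1+\deg\beta>0.
\]
As $\rH^1(T,K_T+\ell)=0$, the divisor $K_T+2\ell$ is effective, which proves the claim.

Consequently every class in $\cF(W',mH)$ pushes forward to zero on $T$. The kernel of $N_1(W')\to N_1(T)$ has dimension one, so we conclude by Lemma \ref{lemm:birational}.
\end{proof}

\section{Construction of the variety $X$}

Embed $U$ in $\bP^{3m+2}$ by the Segre embedding, with hyperplane class $A=H+\ell$. Let $X$ be the blow-up of the vertex of the projective cone over $U$ in $\bP^{3m+3}$. It is the $\bP^1$-bundle
\[
q:X=\bP_U(\cO_U\oplus\cO_U(-A))\to U.
\]
Let $\Sigma_0$ be the exceptional divisor, and let $\Sigma_\infty$ be the hyperplane section defined by the last coordinate. These are disjoint sections of $q$, and $\Sigma_\infty\sim\Sigma_0+A$. We have
\begin{equation}\label{eq:L}
L:=-K_X\sim\Sigma_0+\Sigma_\infty+mH\sim2\Sigma_\infty-A+mH.
\end{equation}
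The divisor $\Sigma_\infty$ is base point free, and it is big on every subvariety not contained in $\Sigma_0$. Since $\Sigma_\infty+A$ is ample and $2L\sim(\Sigma_\infty+A+2mH)+3\Sigma_0$, the divisor $L$ is big and $\mathbf B_+(L)\subset\Sigma_0$. The variety $X$ is rational of Picard rank $3$, so it is almost Fano. We define
\[
X^\circ=q^{-1}(U^\circ)\setminus\Sigma_0,\qquad V=X\setminus X^\circ.
\]
Finally, let $\Phi_n:X_n\to X^\circ$ be the base change of $\varphi_n$ along $q$.

\subsection{Classifying thin maps}

\begin{prop}\label{prop:X}
Let $f:Y\to X$ be a thin map over $\overline k$ whose image meets $X^\circ$. Then $(a,b)\le(1,3)$. If equality holds, then $Y$ is birational over $X$ to $X_n$ for some $n\neq1$. In this case $\kappa(K_Y+f^*L)=0$ and $f$ is not face contracting.
\end{prop}

\begin{proof}
On $Y$ the divisor $\Sigma_0$ is effective and $\Sigma_\infty$ is big, so $L$ is big. After a birational modification of $Y$, the Stein factorization of $q\circ f$ gives morphisms
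\[
Y\xrightarrow{\ r\ }W\xrightarrow{\ g\ }U,
\]
where $r$ is surjective with connected fibers and $g$ is as in Proposition \ref{prop:U}. Set $D=K_W+mH$. This divisor is pseudo-effective.

If $r$ is birational, we may assume that $Y=W$. Then $K_Y+L=D+\Sigma_0+\Sigma_\infty$ is big and $a<1$. Otherwise $Y\to X\times_UW$ is dominant and generically finite. Let $\delta$ be its degree.

Suppose that $\delta\ge2$. Choose a small rational $\epsilon>0$ and a general member $\Sigma$ of $|f^*\Sigma_\infty|$. Then $\Theta=\epsilon f^*\Sigma_0+(1-\epsilon)\Sigma$ defines a klt pair. If a general fiber of $r$ has genus $\gamma$, then $K_Y+\Theta$ has degree $2\gamma-2+\delta\ge0$ on it, and this degree can vanish only when $\gamma=0$. By Theorem \ref{theo:bp}, $K_{Y/W}+\Theta$ is pseudo-effective. Therefore
\[
K_Y+L\sim_{\bQ}(K_{Y/W}+\Theta)+r^*D+(1-\epsilon)\Sigma_0+\epsilon\Sigma_\infty
\]
is big, and again $a<1$.

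We may now assume that $Y=X\times_UW$. Then $K_Y+L=r^*D$ is pseudo-effective but not big, so $a=1$. The map $r_*$ has a one-dimensional kernel and sends $\cF(Y,L)$ into $\cF(W,mH)$. Hence
\[
b\le1+\dim\cF(W,mH).
\]
By Proposition \ref{prop:U} we get $b\le2$, unless $g=\varphi_n\circ\mu$ with $\mu$ birational. In the latter case $Y$ is birational to $X_n$, and $n\ne1$ because $f$ is thin.

In this last case we may take $\mu:W\to U$ to be a morphism which is an isomorphism over $U^\circ$. Then $D=K_W-\mu^*K_U$ is effective and exceptional, so $\kappa(K_Y+L)=0$. By Lemma \ref{lemm:birational} we have $\cF(W,mH)\cong\Nef_1(U)$, which has dimension $2$. So $b\le3$. In the span of $\cF(W,mH)$, the kernel of $H$ is generated by the class $c$ of a general fiber of $W\to P$. Since $g_*c\neq0$, the map $g_*$ is injective on this span. The kernel of $r_*$ is generated by a ruling, which is not contracted by $f$. Thus $f_*$ is injective on the span of $\cF(Y,L)$.
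\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}(1):]
A smooth variety with a rational point is geometrically integral. So it suffices to consider thin maps over $k$ with geometrically integral source. If such a map meets $X^\circ$ and has $(a,b)\ge(1,3)$, then the same is true over $\overline k$. By Proposition \ref{prop:X} it has $(a,b)=(1,3)$, it is dominant with $\kappa(K_Y+f^*L)=0$, and it is not face contracting. Hence it does not contribute to the geometric exceptional set. Finally $\mathbf B_+(L)\subset V$.
\end{proof}

\begin{lemm}\label{lemm:E}
The set $\mathcal E$ of Theorem \ref{theo:main} is contained in $V(k)\cup\bigcup_{n\ne1}\Phi_n(X_n(k))$.
\end{lemm}

\begin{proof}
Let $f:Y\to X_k$ be a thin map with $(a,b)\ge(1,3)$, and let $y\in Y(k)$ map into $X^\circ$. By Proposition \ref{prop:X}, over $\overline k$ there is a birational map $Y\dashrightarrow X_n$ over $X$ with $n\ne1$. The function field of $X$ is purely transcendental over that of $U$, so the covers $\Phi_n$ and $\varphi_n$ have the same automorphism group. This group is trivial by Lemma \ref{lemm:sections}(3). Thus the birational map is unique, and so it is defined over $k$. Since $Y$ is normal and $\Phi_n$ is finite, it is a morphism on $f^{-1}(X^\circ)$. Hence $f(y)\in\Phi_n(X_n(k))$.
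\end{proof}

\subsection{Counting points}

We first find a cubic of large rank with prescribed local behavior.

\begin{lemm}\label{lemm:rank}
Let $S$ be a finite set of finite places, let $\Omega\subset X^\circ(k_S)$ be open and non-empty, and let $Z'\subset X(k)$ be thin. There is a point of $X^\circ(k)\setminus Z'$ in $\Omega$ whose image $t\in P^\circ(k)$ satisfies $\operatorname{rank}J_t(k)\ge m$.
\end{lemm}

\begin{proof}
By Theorem \ref{theo:serre}, after adding conditions at further places we may assume that $\Omega$ contains no point of $Z'$. Let $U^{(m)}$ be the $m$-fold fiber product of $U^\circ$ over $P^\circ$. It is smooth and geometrically integral of dimension $2m$. A smooth cubic in $P$ is the only member of $P$ through $m$ general points on it. So $U^{(m)}\to(\bP^2)^m$ is birational, and $U^{(m)}$ is $k$-rational.

Let $Y=X^\circ\times_{U^\circ}U^{(m)}$, formed using the first of the $m$ points. It is the total space of a line bundle on $U^{(m)}$, so it is smooth and $k$-rational. The sections $w(p_1),\dots,w(p_m)$ of the relative Jacobian over $Y$ are independent, as one sees by varying one $p_i$ at a time. By Theorem \ref{theo:neron} they specialize to independent points outside a thin set $Z''\subset Y(k)$.

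The preimage of $\Omega$ in $Y(k_S)$ is open. It is non-empty, since we may take all the $p_i$ equal. Theorem \ref{theo:serre} gives a non-empty open condition at places outside $S$ which excludes $Z''$. Weak approximation on $Y$ provides a rational point satisfying both conditions.
\end{proof}

Let $\sH$ be the multiplicative Weil height relative to $k$ on projective space. We regard a point $x\in X^\circ(k)$ as a point $[\mathbf x:y]$ of the cone. Its image in $U$ is $u=[\mathbf x]$, and we write $t=\pi(u)$. By \eqref{eq:L}, any anticanonical height satisfies
\begin{equation}\label{eq:height}
\sH_{-K_X}(x)\asymp\sH(x)^2\,\sH(u)^{-1}\,\sH(t)^m.
\end{equation}

\begin{lemm}\label{lemm:fiber}
Let $S$ be a finite, possibly empty, set of finite places. Let $\Omega\subset X^\circ(k_S)$ be open, let $\Omega'\subset q(\Omega)$ be compact, and fix $t\in P^\circ(k)$. There is a constant $c>0$ with the following property for all sufficiently large $B$. If $u\in U(k)\cap\Omega'$ lies over $t$ and $\sH(u)\le B^{1/2}$, then
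\[
\#\{\,x\in X^\circ(k)\cap\Omega\ |\ q(x)=u,\ \sH_{-K_X}(x)\le B\,\}\ge cB.
\]
\end{lemm}

\begin{proof}
All implied constants will be independent of $u$ and $B$. Put $d=[k:\bQ]$, and let $|\cdot|$ denote the largest absolute value of a conjugate. By the finiteness of the class group and Dirichlet's unit theorem, $u$ has integral coordinates $\mathbf x$ with $|\mathbf x|\ll\sH(u)^{1/d}$. The ideal they generate has bounded norm. So $\mathbf x$ lies in a fixed compact set of vectors over $k_S$ which are non-zero at each place and lie over $\Omega'$.

By compactness, there are finitely many $y_i\in k$ and a positive integer $N_0$, divisible by the primes in $S$, with the following property. For every such $\mathbf x$ there is an index $i$ such that $[\mathbf x:y_i+N_0s]\in\Omega$ whenever $s\in k$ is integral at $S$.

Choose a small constant $\eta>0$ and set
\[
R_1=\eta\,(B\,\sH(u))^{1/2d},\qquad R_2=\eta^2(B/\sH(u))^{1/2d}.
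\]
Consider the coprime pairs $(\xi,\zeta)\in\cO_k^2$ such that $|\xi|\le R_1$, $\zeta\equiv1\pmod{N_0}$, and every conjugate of $\zeta$ has absolute value in $[R_2/2,R_2]$. Each pair gives a point
\[
x=[\zeta\mathbf x:\zeta y_i+N_0\xi]\in\Omega
\]
with $\sH(x)\ll R_1^d$. By \eqref{eq:height} we have $\sH_{-K_X}(x)\le B$ when $\eta$ is small. Two pairs giving the same point differ by a unit whose conjugates are bounded by $2$. So each point arises boundedly often, and it remains to count the pairs.

Write $\theta(\zeta)=\prod_{\mathfrak p\mid\zeta}(1-\mathrm N\mathfrak p^{-1})$. The lattice $\zeta\cO_k$ has a fundamental domain of diameter $O(R_2)$, and $R_2\le\eta R_1$. Thus, for small $\eta$, each $\zeta$ allows $\gg R_1^d\,\theta(\zeta)$ values of $\xi$. Since $R_2\ge\eta^2B^{1/4d}$, there are $\gg R_2^d$ choices of $\zeta$. A non-zero ideal $\mathfrak d$ contains $O(R_2^d/\mathrm N\mathfrak d)$ non-zero elements of size at most $R_2$, so
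\[
\sum_\zeta\theta(\zeta)^{-1}\ll\sum_{\mathfrak d\text{ squarefree}}\frac{R_2^d}{\mathrm N\mathfrak d}\prod_{\mathfrak p\mid\mathfrak d}\frac1{\mathrm N\mathfrak p-1}\ll R_2^d.
\]
The Cauchy--Schwarz inequality gives $\sum_\zeta\theta(\zeta)\gg R_2^d$. The number of pairs is therefore $\gg(R_1R_2)^d\gg B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}(2):]
By Theorem \ref{theo:serre} there is a non-empty finite set $S$ of finite places and a non-empty open set $\Omega\subset X^\circ(k_S)$ containing no point of $Z$. We may assume that $\Omega$ has compact closure in $X^\circ(k_S)$.

Let $v\in S$ and let $t$ range over the image of $\Omega$ in $P^\circ(k_v)$. The $j$-invariant of $J_t$ is then bounded. The group $J_t(k_v)$ is filtered by a pro-$p$ group, where $p$ is the residue characteristic, the group of smooth points of the reduction, and a group of order at most $\max(4,-v(j))$ (\cite[Sections VII.2 and VII.6]{Sil09}). Hence there is an integer $M\ge3$, depending only on $S$ and $\Omega$, such that the order of the profinite group $J_t(k_v)$ involves only primes $\le M$.

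Apply Lemma \ref{lemm:rank} to $\Omega$ and the thin set $\bigcup_{2\le|n|\le M}\Phi_n(X_n(k))$. Let $(t,p_0)\in U(k)$ be the image of the resulting point, and write $J=J_t$. Then $J(k)$ has rank $r\ge m$. We claim that
\begin{equation}\label{eq:indivisible}
w(p_0)\notin\lambda J(k)\qquad\text{for every prime }\lambda\le M,\ \lambda\ne3.
\end{equation}
Indeed, suppose that $w(p_0)\in\lambda J(k)$, and choose the sign so that $n=\pm\lambda$ has the form $3j+1$. There is a $Q\in J(k)$ with $nQ=-j\,w(p_0)$. Then \eqref{eq:phi} gives $\varphi_n(p_0+Q)=p_0$, contrary to our choice of point.

The set $q(\Omega)$ is open, so it contains a compact neighborhood $\Omega'$ of $(t,p_0)$. By the choice of $M$, the subgroups $(M!)^eJ(k_S)$ shrink to $0$ as $e$ grows. Fix $e\ge1$ so large that $\Lambda=(M!)^eJ(k)$ is torsion-free and $(t,p_0+Q)\in\Omega'$ for all $Q\in\Lambda$. Then $\Lambda$ is a lattice of rank $r$, which we equip with the norm $\|Q\|=\hat h(Q)^{1/2}$ coming from the N\'eron--Tate height.

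Call $Q\in\Lambda$ good if
\[
w(p_0+Q)=w(p_0)+3Q
\]
lies in $\lambda J(k)$ for no prime $\lambda\neq3$. Every $n\equiv1\pmod3$ other than $1$ has a prime factor different from $3$. So \eqref{eq:phi} and Lemma \ref{lemm:E} show that, for good $Q$, no point of $X^\circ(k)$ above $(t,p_0+Q)$ belongs to $\mathcal E$.

We now count the good $Q$ with $\|Q\|\le R$. By \eqref{eq:indivisible}, the primes $\lambda\le M$ impose no condition. A prime $\lambda>M$ does not divide $3[J(k):\Lambda]$, so it excludes exactly one coset of $\lambda\Lambda$. The point $w(p_0)+3Q$ is torsion for at most one $Q$. For all other $Q$ in the ball it is non-torsion of norm $O(R)$, so it can only be divisible by primes $\lambda\ll R$. Each of these primes excludes $O((R/\lambda)^r)$ elements of the ball. Hence, for any $M'>M$, the primes larger than $M'$ exclude $O(R^r/(M')^{r-1})$ elements in total. We treat the primes up to $M'$ by the Chinese remainder theorem and then let $M'\to\infty$. This shows that the good elements have density
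\[
\prod_{\lambda>M}(1-\lambda^{-r})>0
\]
in $\Lambda$.

Finally, $\log\sH(t,p_0+Q)\ll1+\|Q\|^2$. Taking $R$ to be a small multiple of $(\log B)^{1/2}$, we obtain $\gg(\log B)^{r/2}$ good elements $Q$ with $\sH(t,p_0+Q)\le B^{1/2}$. By Lemma \ref{lemm:fiber}, above each of the points $(t,p_0+Q)$ there are at least $cB$ points of $X^\circ(k)\cap\Omega$ with anticanonical height at most $B$. None of them lies in $\mathcal E\cup Z$. Since $r\ge m$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:ranks}:]
When $m=9$, the system $P$ contains every plane cubic. So the given elliptic curve is $C_t$ for some $t\in P^\circ(k)$. Counting lattice points for the N\'eron--Tate height gives $\gg(\log B)^{r/2}$ points $u\in U(k)$ over $t$ with $\sH(u)\le B^{1/2}$. Now apply Lemma \ref{lemm:fiber} with $S$ empty.
\end{proof}

\end{document}
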